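# The isospectral set of reflectionless matrix Schrödinger operators

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gesztesy and Sakhnovich constructed a class of reflectionless $m\times m$ Schrödinger potentials with a prescribed $n$-gap spectrum. We determine all such potentials. They form a space homeomorphic to $U(m)^n$, on which translation and the matrix KdV flow act linearly. The classification extends to infinitely many gaps, namely to every regular Widom set of finite total gap length that satisfies the Direct Cauchy Theorem. Under a further condition, which holds for all homogeneous sets, every such potential is almost periodic and is the initial value of a global solution of matrix KdV that is almost periodic in space and time.

## 1. Introduction

### 1.1 Setting

Let $Q$ be a bounded measurable Hermitian $m\times m$ potential. Put $H_Q=-d^2/dx^2+Q$ in $L^2(\mathbb R;\mathbb C^m)$ and $\tau_xQ=Q(\cdot+x)$. Let $\psi_\pm(x,z)$ be the matrix solutions of $-\psi''+Q\psi=z\psi$ that are square integrable at $\pm\infty$, with $\psi_\pm(0,z)=I$. The Weyl matrices $M_\pm(z)=\pm\psi_\pm'(0,z)$ are Herglotz functions.

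Throughout,
$$E=[0,\infty)\setminus\bigcup_{j\in J}(a_j,b_j),\qquad \ell:=\sum_j(b_j-a_j)<\infty,\qquad \Omega=\mathbb C\setminus E .$$
Here $J=\{1,\dots,n\}$ or $J=\mathbb N$, and the closed gaps $\Delta_j=[a_j,b_j]\subset(0,\infty)$ are disjoint.

The **isospectral set** $\mathcal R_m(E)$ consists of all $Q$ with $\sigma(H_Q)\subset E$ that are reflectionless in the sense of [GS, (1.4)]:
$$M_+(\lambda+i0)=-M_-(\lambda+i0)^*\quad\text{for a.e. }\lambda\in E. \tag{1}$$
Its elements turn out to be continuous. We give it the topology of locally uniform convergence.

Let $g$ be the Green function of $\Omega$, and put $S(\rho)=\sum_j\max_{\lambda\in\Delta_j}g(\lambda,-\rho)$ for $\rho>0$. We use three conditions.

* **(W)** $\Omega$ is Dirichlet regular and $S(1)<\infty$ (Widom's condition).
* **(DCT)** Every single-valued Smirnov class function $f$ on $\Omega$ with $f(\lambda\pm i0)(1+\lambda)^{-2}\in L^1(E)$ satisfies
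$$f'(-1)=\frac1{2\pi i}\int_E\frac{f(\lambda+i0)-f(\lambda-i0)}{(1+\lambda)^2}\,d\lambda .$$
* **(L)** $\int_1^\infty S(\rho)\,d\rho/\rho<\infty$.

The set $E$ is *homogeneous* if $|E\cap(\lambda-y,\lambda+y)|\ge cy$ for some $c>0$ and all $\lambda\in E$, $y>0$. Finite-gap sets and many Cantor sets are homogeneous. Homogeneous sets satisfy (W) and (DCT) [JM, SY97]. We show in Section 8 that they also satisfy (L).

### 1.2 Previous results

For $m\ge2$, Gesztesy and Sakhnovich [GS] constructed a class of elements of $\mathcal R_m(E)$ for finite-gap $E$, and showed that they solve stationary KdV equations. Belokolos, Gesztesy, Makarov and Sakhnovich [BGMS] determined $\mathcal R_m(E)$ when there is at most one gap. In that case every potential is diagonal in a constant basis. Matrix versions of Remling's theorems were obtained recently for discrete operators [A, CF].

To my knowledge, for $m\geq 2$ and two or more gaps, neither the structure of $\mathcal R_m(E)$ nor the almost periodicity of its elements has been established.

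For $m=1$ much more is known. The set $\mathcal R_1(E)$ is a torus of almost periodic potentials. This is due to Sodin and Yuditskii for homogeneous $E$ [SY95], and it holds under (W) and (DCT); see [SY97, DY, EVY]. Without (DCT), almost periodicity can fail [VY, DY]. See [BLY] for $2\times2$ canonical systems, [DLS] for other notions of almost periodicity, and [BDGL, EVY] for KdV. All of this work concerns scalar Weyl functions.

### 1.3 New results

Give $U(m)^J$ the product topology. For $U=(U_j)\in U(m)^J$ and $\theta\in\mathbb R^J$, write $e^{i\theta}U=(e^{i\theta_j}U_j)$. Conjugation and transposition act on each component.

**Theorem 1 (classification).** *Assume (W) and (DCT). There is $\eta\in\mathbb R^J$, depending only on $E$, such that the following hold for every $m$.*

*(a) Every $Q\in\mathcal R_m(E)$ is continuous with $\|Q\|_\infty\le\ell$. The operator $H_Q$ has purely absolutely continuous spectrum $E$, of uniform multiplicity $2m$.*

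*(b) There is a homeomorphism*
$$\mathcal A:\mathcal R_m(E)\longrightarrow U(m)^J$$
*with $\mathcal A(VQV^*)=V\mathcal A(Q)V^*$ for $V\in U(m)$, and $\mathcal A(\overline Q)=\mathcal A(Q)^T$.*

*(c) For each $x$, the tuple $\mathcal A(\tau_xQ)$ is conjugate to $e^{ix\eta}\mathcal A(Q)$ by a single unitary matrix. In particular, the eigenvalues of $Q(x)$ are almost periodic in $x$.*

**Theorem 2 (linearization).** *Assume also (L); for instance, let $E$ be homogeneous. There is a second homeomorphism $\mathcal A_\infty$ with the properties in Theorem 1(b), for which the following hold.*

*(a) $\mathcal A_\infty(\tau_xQ)=e^{ix\eta}\mathcal A_\infty(Q)$. Every $Q\in\mathcal R_m(E)$ is Bohr almost periodic, and its frequency module is the group generated by the $\eta_j$.*

*(b) There is $\zeta\in\mathbb R^J$, depending only on $E$, such that for every $Q\in\mathcal R_m(E)$ the function*
$$q(\cdot,t)=\mathcal A_\infty^{-1}\big(e^{it\zeta}\mathcal A_\infty(Q)\big)$$
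*solves $q_t=3(q^2)_x-q_{xxx}$ in distributions, with $q(\cdot,0)=Q$. It is Bohr almost periodic on $\mathbb R^2$. If $J$ is finite, it is a classical solution.*

**Corollary 3.**

*(i) If $E$ has $n$ gaps, then $\mathcal R_m(E)\cong U(m)^n$ is a compact connected manifold of dimension $nm^2$. Its elements are quasi-periodic, and they are exactly the translates of the Gesztesy–Sakhnovich potentials.*

*(ii) In Theorem 2, one element of $\mathcal R_m(E)$ has period $L$ if and only if all do. This happens exactly when $L\eta\in(2\pi\mathbb Z)^J$.*

*(iii) In Theorem 1, a subspace of $\mathbb C^m$ reduces every $Q(x)$ if and only if it reduces every component of $\mathcal A(Q)$. With one gap, $Q$ is therefore diagonal in a constant basis, as in [BGMS]. With two or more gaps, the irreducible potentials form an open dense set.*

I do not know whether (L) can be dropped from Theorem 2. No uniqueness is claimed for the KdV initial value problem.

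The map $\mathcal A$ is a non-abelian Abel map. It records the monodromy of a canonical frame of the bundle of Weyl solutions. The use of factorization and of (DCT) follows the scalar theory [SY95, SY97]. Hardy spaces of flat unitary bundles go back to Widom [W] and Abrahamse–Douglas [AD]. Injectivity of $\mathcal A$ will come from a rank argument, and surjectivity from invariance of domain applied to the family of [GS].

## 2. Preliminaries

### 2.1 Weyl matrices

Put $\kappa=\sqrt{-z}$, with $\operatorname{Re}\kappa>0$ off $[0,\infty)$, and
$$G=-(M_++M_-)^{-1},\qquad D=\tfrac12(M_+-M_-),\qquad \mathcal J=\begin{pmatrix}0&I\\-I&0\end{pmatrix},$$
$$\mathcal M=\begin{pmatrix}I&0\\D&I\end{pmatrix}\begin{pmatrix}G&0\\0&-\frac14G^{-1}\end{pmatrix}\begin{pmatrix}I&D\\0&I\end{pmatrix}. \tag{2}$$
Direct multiplication gives
$$K:=\begin{pmatrix}I\\M_+\end{pmatrix}G\,(I,\,-M_-)=\mathcal M+\tfrac12\mathcal J,\qquad (\mathcal M\mathcal J)^2=\tfrac14I. \tag{3}$$

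We use the following standard facts; see [GS, §2] and [GKM].

* $\mathcal M$ is Herglotz, and its measure is a spectral measure of $H_Q$. It is holomorphic exactly off $\sigma(H_Q)$.
* Replacing $Q$ by $\tau_xQ$ replaces $\mathcal M(z)$ by $T(x,z)\mathcal M(z)T(x,\bar z)^*$, where $T$ is the transfer matrix.
* The pair $M_\pm$ determines $Q$.
* If uniformly bounded potentials converge weak-$*$, their Weyl matrices converge locally uniformly in $\mathbb C_+$. Indeed, the transfer matrices converge and the Weyl disks shrink to points.
* $M=M_+(z;\tau_xQ)$ satisfies the Riccati equation $\partial_xM+M^2=Q-z$, and as $\kappa\to+\infty$,
$$M_\pm(-\kappa^2)=-\kappa-\int_0^\infty e^{-2\kappa y}Q(\pm y)\,dy+O(\kappa^{-3}). \tag{4}$$

Let $E^{(N)}\supset E$ be the set that has only the gaps with $j\le N$. Call a sequence $(E_k)$ *admissible* if either $E_k=E$ for all $k$, or $E_k=E^{(N_k)}$ with $N_k\to\infty$.

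**Lemma 4.** *The set $\mathcal R_m(E)$ is translation invariant. Its elements are continuous and bounded by $\ell$. For each such element and each unit vector $v$, there are $\mu_j(v)\in\Delta_j$ with*
$$2\kappa\,v^*G(z)v=\prod_j\frac{z-\mu_j(v)}{\sqrt{(z-a_j)(z-b_j)}}. \tag{5}$$
*If $(E_k)$ is admissible, every sequence $Q_k\in\mathcal R_m(E_k)$ has a subsequence converging locally uniformly to some $Q\in\mathcal R_m(E)$. Along it, $K_k\to K$ locally uniformly in $\Omega$, and each $\mu_j(v)$ converges to its value for $Q$. In particular, $\mathcal R_m(E)$ is compact.*

*Proof.* Condition (1) says that $G^*=-G$ and $D^*=D$ a.e. on $E$. Equivalently, $\operatorname{Re}\mathcal M=0$ a.e. on $E$. This condition is translation invariant.

The Herglotz function $v^*Gv$ increases on each component of $\mathbb R\setminus E$. Thus $\xi_v=\pi^{-1}\arg v^*G(\lambda+i0)v$ equals $0$ on $(-\infty,0)$ and $\frac12$ on $E$. For some $\mu_j\in\Delta_j$, it equals $1$ on $(a_j,\mu_j)$ and $0$ on $(\mu_j,b_j)$. The exponential Herglotz representation and (4) give (5).

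Comparing the next terms of (4) and (5) gives, at Lebesgue points $x$ of $Q$,
$$v^*Q(x)v=\int_{[0,\infty)\setminus E}\big(1-2\xi_v(\lambda;\tau_xQ)\big)\,d\lambda. \tag{6}$$
The same formula holds for $Q\in\mathcal R_m(E_k)$, because the integrand then vanishes on $E_k$.

When scalar Herglotz functions converge to a nonzero limit, their boundary arguments converge weak-$*$. So the right side of (6) is weak-$*$ continuous in $\tau_xQ$. It is also bounded by $\ell$. Hence $Q$ has a continuous representative, and $\|Q\|_\infty\le\ell$.

Given $Q_k$, pass to a weak-$*$ limit $Q$. The measures of $\mathcal M_k$ are supported in $E_k$. Therefore $\mathcal M_k\to\mathcal M$ locally uniformly in $\Omega$, and $\sigma(H_Q)\subset E$. Convergence of the arguments of $w^*\mathcal M_kw$, for $w\in\mathbb C^{2m}$, gives $\operatorname{Re}\mathcal M=0$ a.e. on $E$. It also gives convergence of $\mu_j(v)=a_j+\int_{\Delta_j}\xi_v$.

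Finally, if $x_k\to x$, then $\tau_{x_k}Q_k\to\tau_xQ$ weak-$*$, and (6) gives $Q_k(x_k)\to Q(x)$. ∎

### 2.2 Function theory

Assume (W) from now on. We regard multivalued functions on $\Omega$ as functions on the universal cover $\mathbb D$. We fix one lift of $\mathbb C\setminus[0,\infty)$, which defines the *principal branch*.

Let $N^+$ be the Smirnov class of $\mathbb D$, and let
$$\mathcal N=\{f/b:\ f\in N^+,\ b\text{ a Blaschke product}\}.$$
This is an algebra, and its holomorphic members lie in $N^+$. Its units are the products of an outer function and a quotient of Blaschke products. For matrices, membership is meant entrywise.

We use two facts about regular Widom domains with real boundary [SY97]; see also [BLY, §2].

* **(F1)** Harmonic measure is equivalent to Lebesgue measure on $E$. Up to null sets, $\partial\mathbb D$ modulo the deck group is identified with the two shores $E\pm i0$, compatibly with boundary values.
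* **(F2)** [SY97, Theorem D] Let $f\not\equiv0$ be a Herglotz function, meromorphic in $\Omega$, with $f(\bar z)=\overline{f(z)}$. If its poles satisfy $\sum_{\mu\neq-1} g(\mu,-1)<\infty$, then $f$ is a unit of $\mathcal N$.

In particular, polynomials with real zeros are units, and $\kappa$ is outer.

Let $Q\in\mathcal R_m(E)$. We have $G>0$ on $(-\infty,0)$ and $G'>0$ in the gaps. So $\det G$ has at most $m$ zeros in each gap, counted with multiplicity, and no other zeros. The same holds for the leading principal submatrices $G_i$.

Each quotient $\det G_i/\det G_{i-1}=1/(G_i^{-1})_{ii}$ is Herglotz. By (F2), $\det G$ is a unit. The poles of $M_\pm$ are simple and lie among the zeros of $\det G$. By (F2) and polarization, $G$ and $M_\pm$ belong to $\mathcal N$.

## 3. The Abel map

For $Q\in\mathcal R_m(E)$ and a.e. $\lambda\in E$, put
$$W(\lambda)=2\sqrt\lambda\,\operatorname{Im}G(\lambda+i0)=\sqrt\lambda\,\big(\operatorname{Im}M_+(\lambda+i0)\big)^{-1}>0. \tag{7}$$

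**Definition.** A *frame* of $Q$ is a holomorphic $m\times m$ matrix function $\Phi$ on $\mathbb D$ such that:

1. $\Phi$ and $\Phi^{-1}$ belong to $\mathcal N$;
2. $\Phi\Phi^*=W$ a.e. on the boundary;
3. the matrices $Y=\begin{pmatrix}I\\M_+\end{pmatrix}\Phi$ and $X=\Phi^{-1}G\,(I,\,-M_-)$ are holomorphic.

Note that
$$YX=K,\qquad X\mathcal JY=-I. \tag{8}$$
Since $K$ is holomorphic, condition 3 is equivalent to $Y$ being holomorphic and of rank $m$ everywhere.

**Lemma 5.** *A frame exists. It is unique up to a constant unitary factor on the right.*

*Proof.* The functions $\det(2\kappa G)$ and $2\kappa\operatorname{tr}G$ are units. So $\log\det W$ and $\log\operatorname{tr}W$ are integrable on $\partial\mathbb D$.

Apply the Wiener–Masani factorization theorem [RR] to the bounded weight $W/\operatorname{tr}W$, and multiply by a scalar outer function. This gives a matrix function $O$ with $O^{\pm1}\in N^+$ and $OO^*=W$.

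Let $b$ be the Blaschke product over the lifted poles of $M_+$. The space
$$\mathcal L=\{h\in H^2(\mathbb D;\mathbb C^m):\ M_+Oh\text{ is holomorphic}\}$$
is closed and shift invariant, and it contains $bH^2$. By the Beurling–Lax theorem [RR], $\mathcal L=BH^2$ for a square inner function $B$, and $bB^{-1}\in H^\infty$. Thus $\Phi=OB$ satisfies conditions 1 and 2, and $Y$ is holomorphic.

Let $f$ be a column of $G(I,-M_-)$. Since $K$ is holomorphic, so are $f$ and $M_+f$. Hence $O^{-1}f\in N^+$, and $oO^{-1}f\in\mathcal L$ for a suitable scalar outer function $o$. It follows that $\Phi^{-1}f$ is holomorphic. So $X$ is holomorphic.

If $\tilde\Phi$ is another frame, then $\Phi^{-1}\tilde\Phi=-X\mathcal J\tilde Y$ is holomorphic, and so lies in $N^+$. Its boundary values are unitary, so it is contractive in $\mathbb D$. The same is true of its inverse. It is therefore unitary-valued, hence constant. ∎

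Deck transformations map frames to frames. So the principal branch satisfies
$$\Phi(\lambda-i0)=\Phi(\lambda+i0)\,U_j\qquad(a_j<\lambda<b_j) \tag{9}$$
with constant $U_j\in U(m)$. Since $M_+$ is holomorphic at $-1$, the matrix $\Phi(-1)$ is invertible. We define
$$\mathcal A(Q)=(U_j)_{j\in J},\quad\text{using the unique frame with }\Phi(-1)>0.$$
The functions $V\Phi V^*$ and $\overline{\Phi(\bar z)}$ are frames of $VQV^*$ and $\overline Q$. This gives the two symmetries in Theorem 1(b).

We need two interior estimates. The function (5) is a unit, so the harmonic extension of $\log v^*Wv$ is
$$u_v(z)=\sum_j\Big(\log\frac{|z-\mu_j(v)|}{\sqrt{|z-a_j||z-b_j|}}+g(z,\mu_j(v))\Big).$$
Since $\Phi\in N^+$,
$$\log\|v^*\Phi(z)\|^2\le u_v(z). \tag{10}$$

Next, $(\det\Phi)^2/\det(2\kappa G)$ is a unit with unimodular boundary values, so it is a quotient of Blaschke products. Also $\det\Phi$ divides $\det G$, because $X$ is holomorphic. Hence
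$$\log|\det\Phi(z)|^2=\log|\det 2\kappa G(z)|+\sum_j\sum_{i=1}^m\epsilon_{ji}\,g(z,\nu_{ji}),\qquad\epsilon_{ji}=\pm1,\quad\nu_{ji}\in\Delta_j. \tag{11}$$
Here the $\nu_{ji}$ list the zeros of $\det G$, padded with gap endpoints, where $g=0$.

**Lemma 6.** *Let $(E_k)$ be admissible, and let $Q_k\in\mathcal R_m(E_k)$ converge to $Q\in\mathcal R_m(E)$. Any sequence of frames $\Phi_k$ of $Q_k$ has a subsequence converging locally uniformly to a frame of $Q$. Consequently $\mathcal A(Q_k)_j\to\mathcal A(Q)_j$ for every $j$.*

*Proof.* Each compact subset of $\Omega$ eventually lies in $\mathbb C\setminus E_k$. The Green functions satisfy $g_k\le g$. By Dini's theorem, $g_k(z,\cdot)\to g(z,\cdot)$ uniformly on each $\Delta_j$, for $z\notin[0,\infty)$.

The $j$th term of $u_v$ is continuous in $(z,\mu_j)\in\Omega\times\Delta_j$. For $z$ in a compact set and large $j$, Harnack's inequality bounds it by $C\big(|\Delta_j|+\max_{\Delta_j}g(\cdot,-1)\big)$, which is summable. So (10) bounds the $\Phi_k$ locally uniformly.

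Pass to a subsequence along which $\Phi_k\to\Phi$ on the cover of $\Omega$, and all $\epsilon_{ji}$ and $\nu_{ji}$ converge. By Lemma 4 and dominated convergence, $\Phi$ satisfies (10) for $Q$, and an identity of the form (11).

Estimate (10) gives $\Phi\in N^+$ and $\Phi\Phi^*\le W$ on the boundary. Identity (11) shows that $\det\Phi$ is a unit, and that $|\det\Phi|^2=\det W$ on the boundary. Together these give conditions 1 and 2.

The holomorphic functions $Y_k$ and $X_k$ converge locally uniformly to $Y$ and $X$ away from the zeros of $\det G\cdot\det\Phi$. By the maximum principle they converge everywhere. This gives condition 3.

The last assertion follows because the normalization $\Phi_k(-1)>0$ and the relation (9) pass to the limit. ∎

**Lemma 7.** *Assume (L). Every frame has a unitary limit $\Phi(-\infty)=\lim_{\rho\to\infty}\Phi(-\rho)$. The convergence is uniform over all frames of all potentials in $\mathcal R_m(E)$ and in the sets $\mathcal R_m(E^{(N)})$.*

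*Proof.* Put $\delta=S(\rho)+1/\rho$. Harnack's inequality and (L) give $\delta\to0$ as $\rho\to\infty$.

On the disk $|z+\rho|\le\rho/2$, formula (5) gives $2\kappa G=I+O(1/\rho)$, and Harnack's inequality gives $g(z,\mu)\le3g(-\rho,\mu)$ for $\mu>0$. By (10) and (11), on this disk
$$\|\Phi\|\le e^{C\delta},\qquad|\det\Phi|\ge e^{-C\delta}.$$
Hence $\Phi\Phi^*=I+O(\delta)$ there. The same constants serve for $E^{(N)}$, whose Green function is smaller.

Write $\Phi(-\rho+\rho w/2)=\sum_kA_kw^k$. Take the value of $\Phi\Phi^*$ at $w=0$, its mean on $|w|=1$, and its first Fourier coefficient there. These give
$$A_0A_0^*=I+O(\delta),\qquad\sum_{k\ge1}\|A_k\|^2=O(\delta),\qquad\sum_{k\ge0}A_{k+1}A_k^*=O(\delta).$$
So $A_1=O(\delta)$, that is, $\|\Phi'(-\rho)\|\le C\delta/\rho$. This is integrable at infinity by (L). ∎

Under (L), define $\mathcal A_\infty(Q)$ by (9), using the frame with $\Phi(-\infty)=I$. It is conjugate to $\mathcal A(Q)$ and has the same symmetries. By the uniformity in Lemma 7, the last assertion of Lemma 6 also holds for $\mathcal A_\infty$.

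## 4. Injectivity

**Proposition 8.** *Assume (DCT). Suppose that frames $\Phi_1,\Phi_2$ of $Q_1,Q_2\in\mathcal R_m(E)$ have the same matrices $U_j$. Then $\Phi_1=V\Phi_2$ and $Q_1=VQ_2V^*$ for a constant unitary $V$. Hence $\mathcal A$ is injective, and so is $\mathcal A_\infty$ when it is defined.*

*Proof.* Consider the $4m\times4m$ matrix function
$$\widehat K=\widehat Y\widehat X,\qquad\widehat Y=\begin{pmatrix}Y_1\\Y_2\end{pmatrix},\qquad\widehat X=(X_1,X_2).$$
The jumps (9) cancel, so $\widehat K$ is single-valued. It is holomorphic and lies in $\mathcal N$, hence in $N^+$.

By (1) and (7), on the shores $E\pm i0$ we have
$$\widehat X=\pm\frac{i}{2\sqrt\lambda}\,\widehat Y^*.$$
In particular $\|\widehat K\|\le\operatorname{tr}\operatorname{Im}(\mathcal M_1+\mathcal M_2)(\lambda+i0)$ there. This bound is integrable against $(1+\lambda)^{-2}$, so (DCT) gives
$$\widehat K'(-1)=\sum_\pm\int_E(\widehat Y\widehat Y^*)(\lambda\pm i0)\,\frac{d\lambda}{4\pi\sqrt\lambda\,(1+\lambda)^2}. \tag{12}$$

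The right side of (12) is the Gram matrix of the $4m$ rows of $\widehat Y$. The left side equals $\widehat Y'\widehat X+\widehat Y\widehat X'$ at $-1$, and so has rank at most $2m$.

The $2m$ rows of $Y_2$ are linearly independent over $\mathbb C$. Indeed, by (4), an identity $\alpha+\beta M_+\equiv0$ with constant row vectors $\alpha,\beta$ forces $\alpha=\beta=0$. Therefore $Y_1=CY_2$ for a constant matrix $C=(C_{ik})_{i,k=1}^2$. This holds first on the boundary, and then everywhere.

Write $M_a$ for the matrix $M_+$ of $Q_a$. Then
$$\Phi_1=(C_{11}+C_{12}M_2)\Phi_2,\qquad M_1(C_{11}+C_{12}M_2)=C_{21}+C_{22}M_2 .$$
Since $M_a=-\kappa+O(1/\kappa)$, we obtain in turn $C_{12}=0$, $C_{11}=C_{22}=:V$ and $C_{21}=0$. Thus $\Phi_1=V\Phi_2$ and $M_1=VM_2V^{-1}$.

Taking the jump of the last identity across $E$ gives $W_1=VW_2V^{-1}$. Condition 2 gives $W_1=VW_2V^*$. So $V$ is unitary. By (1), $M_+$ determines $M_-$, and therefore $Q_1=VQ_2V^*$. Either normalization of the frames forces $V=I$. ∎

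*Proof of Theorem 1(a).* Continuity and the bound are in Lemma 4. Applying (DCT) to $\mathcal M$ gives
$$\mathcal M'(-1)=\frac1\pi\int_E\frac{\operatorname{Im}\mathcal M(\lambda+i0)}{(1+\lambda)^2}\,d\lambda .$$
Comparison with the Herglotz representation shows that the spectral measure has no singular part. By (2) and (7), its density is positive definite a.e. on $E$. By regularity and (F1), its support is all of $E$. ∎

## 5. Finitely many gaps

In this section $E$ has $n\ge1$ gaps, so (W), (DCT) and (L) hold. Let $r$ be the branch in $\Omega$ of
$$r^2=-z\prod_j(z-a_j)(z-b_j),\qquad r\sim\kappa z^n\ \text{ as }z\to-\infty.$$

Let $Q\in\mathcal R_m(E)$. The argument for (5), applied to $w^*\mathcal Mw$, shows that $P=2r\mathcal M$ is a polynomial of degree at most $n+1$ with Hermitian coefficients. The only change is one possible extra zero in $(-\infty,0]$.

The block $F=P_{11}=2rG$ is monic of degree $n$, and
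$$M_\pm=-rF^{-1}\pm D,\qquad D=F^{-1}P_{12}. \tag{13}$$
The function $D$ is rational, and it vanishes at infinity by (4). Hence for $|\kappa|^2>b_n$ there is a convergent expansion
$$M_+=-\kappa+\sum_{k\ge1}\sigma_k\kappa^{-k}. \tag{14}$$
It depends continuously on $Q$ in the compact set $\mathcal R_m(E)$.

For the coefficients of $\tau_xQ$, the Riccati equation gives $\sigma_1=-Q/2$ and $\sigma_k'=2\sigma_{k+1}-\sum_{i=1}^{k-1}\sigma_i\sigma_{k-i}$. So $Q$ is smooth, each derivative $Q^{(k)}(0)$ is a continuous function on $\mathcal R_m(E)$, and
$$\sigma_1=-\tfrac12Q,\qquad\sigma_2=-\tfrac14Q',\qquad\sigma_3=\tfrac18(Q^2-Q''). \tag{15}$$

### 5.1 Translation

Let
$$\Lambda(z)=-\int_0^z\frac{\prod_j(s-c_j)}{2r(s)}\,ds$$
be the usual abelian integral, with $c_j\in(a_j,b_j)$ chosen so that the integral over each gap vanishes. Then $\operatorname{Re}\Lambda=0$ on $E$, and $\Lambda=\kappa+O(1/\kappa)$ at infinity. In the $j$th gap,
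$$\Lambda(\lambda-i0)-\Lambda(\lambda+i0)=i\eta_j$$
for a real constant $\eta_j$. This defines $\eta$ for finite-gap sets.

**Lemma 9.** $\mathcal A_\infty(\tau_xQ)=e^{ix\eta}\mathcal A_\infty(Q)$.

*Proof.* Put $f=e^{x\Lambda(z)}\psi_+(x,z)$. We show that $f\Phi$ is a frame of $\tau_xQ$.

We have $\partial_xf=\big(\Lambda+M_+(z;\tau_xQ)\big)f$. So (14) gives $f=I+O(1/\kappa)$ at infinity. Since $\psi_+=T_{11}+T_{12}M_+$, formula (13) shows that $(\det F)f$ is holomorphic and bounded by $C(1+|z|)^{mn}$ on every branch.

Because $z\in N^+$, it follows that $(\det F)f\in N^+$. Since $\det F$ is a unit, $f\in\mathcal N$. The inverse $f^{-1}$ is the same function formed for $\tau_xQ$ and $-x$, so $f^{-1}\in\mathcal N$ too. This is condition 1.

On $E$, constancy of the Wronskian gives
$$\psi_+^*\,\operatorname{Im}M_+(\cdot\,;\tau_xQ)\,\psi_+=\operatorname{Im}M_+(\cdot\,;Q).$$
With (7), this is condition 2. The new matrix $Y$ is $e^{x\Lambda}T(x,z)Y$, which is holomorphic and of rank $m$. This is condition 3.

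Finally, $f(-\infty)=I$, and $f$ has the jump $e^{ix\eta_j}$ across the $j$th gap. ∎

### 5.2 Surjectivity

We use the main theorem of Gesztesy and Sakhnovich in the following form.

**Theorem GS** [GS, Corollary 4.2 and Theorems 4.5, 4.8, 5.7]. *Let $F$ be a monic $m\times m$ polynomial of degree $n$ with Hermitian coefficients. Suppose that for each $v\neq0$, the polynomial $v^*Fv$ has a zero in every $\Delta_j$. For each pole $\mu$ of $-rF^{-1}$ in the gaps, let $\Pi_\mu$ be the principal part, and choose $\varepsilon_\mu=\pm1$. Then $-rF^{-1}\pm\sum_\mu\varepsilon_\mu\Pi_\mu$ are the Weyl matrices $M_\pm$ of a potential in $\mathcal R_m(E)$.*

Call $Q\in\mathcal R_m(E)$ *generic* if $\det F$ vanishes at no gap endpoint and $M_+$, $M_-$ have no common pole.

**Lemma 10.** *Every $Q\in\mathcal R_m(E)$ has a generic translate.*

*Proof.* Let $e$ be a gap endpoint. By (3), $(P\mathcal J)^2=r^2I$, and $r^2$ has a simple zero at $e$. So $P(e)\mathcal JP(e)=0$. Differentiating the identity at $e$ shows that $\operatorname{rank}P(e)\ge m$. Also $P(e)$ is semidefinite, as a limit from the adjacent band.

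Hence $P(e)=\pm ZZ^*$, where $Z$ is a $2m\times m$ matrix of rank $m$ with $Z^*\mathcal JZ=0$. Let $\phi$ be the matrix solution at energy $e$ with Cauchy data $Z$. Then
$$F(e;\tau_xQ)=\pm\phi(x)\phi(x)^*,\qquad\phi^*\phi'=\phi'^*\phi.$$
It follows that $\phi'(x)$ maps $\ker\phi(x)$ isomorphically onto $(\operatorname{ran}\phi(x))^\perp$. By Taylor's formula, the zeros of $\det\phi$ are isolated. So the first genericity condition holds for all $\tau_xQ$ with $x$ near some $x_0$.

Suppose that the second condition fails along a sequence $x_k\to x_0$, $x_k\ne x_0$, with common poles $\lambda_k$. These are zeros of $\det F(\cdot\,;\tau_{x_k}Q)$. So, along a subsequence, $\lambda_k\to\mu$ with $\mu$ in an open gap.

There are vector solutions $u_k^\pm$ at energy $\lambda_k$, square integrable at $\pm\infty$, with $u_k^\pm(x_k)=0$ and $\|(u_k^\pm)'(x_k)\|=1$. Along a subsequence they converge locally in $C^1$ to solutions $u^\pm$ at energy $\mu$, with $u^\pm(x_0)=0$.

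The convergence also holds in $L^2$ near $\pm\infty$. Indeed, for a smooth cutoff $\chi$ to that half-line, $\chi u_k^\pm=(H_Q-\lambda_k)^{-1}[H_Q,\chi]u_k^\pm$, and $\mu\notin\sigma(H_Q)$.

Green's formula on the two half-lines starting at $x_k$ now gives
$$(\lambda_k-\mu)\big(\|u^\pm\|^2+o(1)\big)=\pm(x_k-x_0)\big(1+o(1)\big),$$
where the norms are taken on the respective half-lines starting at $x_0$. The two signs contradict each other. ∎

**Proposition 11.** *For finite-gap $E$, the map $\mathcal A$ is onto $U(m)^n$.*

*Proof.* Let $Q$ be generic. At each pole $\mu$ of $-rF^{-1}$, exactly one of $M_\pm$ is singular. By (13), $D=\sum_\mu\varepsilon_\mu\Pi_\mu$ for suitable signs. So $Q$ is one of the potentials of Theorem GS.

By (5) and genericity, $F(a_j)$ and $F(b_j)$ are definite and of opposite signs. So every monic Hermitian polynomial $\tilde F$ of degree $n$ near $F$ satisfies the hypothesis of Theorem GS. Give the sign $\varepsilon_\mu$ to all poles of $-r\tilde F^{-1}$ near $\mu$, and call the resulting potential $\tilde Q$.

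The sum of the principal parts near $\mu$ is a Cauchy integral over a fixed small circle. So the Weyl matrices of $\tilde Q$ depend continuously on $\tilde F$. Since $\mathcal R_m(E)$ is compact and the Weyl matrices determine the potential, $\tilde Q$ depends continuously on $\tilde F$. Also $\tilde Q$ determines $\tilde F$.

By Lemma 6 and Proposition 8, the map $\tilde F\mapsto\mathcal A(\tilde Q)$ is a continuous injection from an open subset of $\mathbb R^{nm^2}$ into $U(m)^n$. The target is a manifold of dimension $nm^2$. By invariance of domain, $\mathcal A(Q)$ is an interior point of the image of $\mathcal A$.

The image is invariant under conjugation. By Lemma 9 it is also invariant under multiplication by $e^{ix\eta}$. Its interior has the same invariances. So Lemma 10 shows that every point of the image is interior.

The image is compact, and it is nonempty by Theorem GS. Since $U(m)^n$ is connected, the image is all of $U(m)^n$. ∎

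## 6. Proofs of Theorem 1(b,c), Theorem 2(a) and Corollary 3

Let $U\in U(m)^J$. By Proposition 11 there is $Q_N\in\mathcal R_m(E^{(N)})$ with $\mathcal A(Q_N)=(U_j)_{j\le N}$. By Lemmas 4 and 6, the sequence $(Q_N)$ has limit points in $\mathcal R_m(E)$, and each limit point $Q$ satisfies $\mathcal A(Q)=U$.

Thus $\mathcal A$ is a continuous bijection between compact metrizable spaces. This proves Theorem 1(b). Moreover,
$$Q_N\to\mathcal A^{-1}(U). \tag{16}$$
Under (L), the map $\mathcal A_\infty$ has the same image as $\mathcal A$, and the same argument applies to it.

Let $\eta^{(N)}$ be the frequency vector of $E^{(N)}$. Take $m=1$ and $U=(1,1,\dots)$. By (16) and Lemmas 6 and 9, $e^{ix\eta_j^{(N)}}$ converges for every real $x$. It is standard that this forces $\eta_j^{(N)}$ to have a finite limit. Call it $\eta_j$.

For general $m$, apply Lemma 9 to $Q_N$ and pass to the limit using (16) and Lemma 6. Since $U(m)$ is compact, conjugacy is preserved in the limit. This gives the conjugacy in Theorem 1(c). The ordered eigenvalues of $Q(0)$ are continuous, conjugation-invariant functions of $\mathcal A(Q)$, so the eigenvalues of $Q(x)$ are almost periodic.

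Under (L), the same limit gives $\mathcal A_\infty(\tau_xQ)=e^{ix\eta}\mathcal A_\infty(Q)$. So $Q$ is a continuous function on the torus $U(1)^J$, evaluated along $x\mapsto e^{ix\eta}$. Hence it is Bohr almost periodic. The torus acts freely on $U(m)^J$, so the hull of $Q$ is isomorphic to the closure of $\{e^{ix\eta}:x\in\mathbb R\}$. This identifies the frequency module and proves Theorem 2(a).

Parts (i) and (ii) of Corollary 3 follow, using Lemma 10 and the first paragraph of the proof of Proposition 11.

For (iii), let $V$ be the orthogonal reflection in the given subspace. By equivariance and injectivity, $VQV^*=Q$ if and only if $V\mathcal A(Q)V^*=\mathcal A(Q)$. The reducible tuples form a closed set, because Grassmannians are compact. If $|J|\ge2$, any tuple can be perturbed so that $U_1$ has simple spectrum and $U_2$ has no zero entry in an eigenbasis of $U_1$. Such a tuple is irreducible. ∎

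## 7. The KdV flow: proof of Theorem 2(b)

We use the classical idea that Darboux transformations at large negative energy generate the KdV flows. It lets us avoid differentiating $\mathcal A_\infty^{-1}$. In Steps 1–3, $J$ is finite.

**Step 1: the Darboux transformation.** For large $p$, put $A(x)=M_+(-p^2;\tau_xQ)$ and $\tilde Q=Q-2A'$. With $d=\partial_x-A$ we have
$$H_Q+p^2=d^*d,\qquad H_{\tilde Q}+p^2=dd^*.$$
So $\sigma(H_{\tilde Q})\subset E\cup\{-p^2\}$. The point $-p^2$ is excluded for large $p$, because $\tilde Q$ stays bounded as $p\to\infty$ by (14).

The Weyl solutions of $\tilde Q$ are $d\psi_\pm$, up to normalization. Writing $A_0=A(0)$, this gives
$$\pm\tilde M_\pm=-A_0-(z+p^2)(\pm M_\pm-A_0)^{-1}. \tag{17}$$
Hence $\tilde Q\in\mathcal R_m(E)$, and on either shore
$$\tilde W=(\lambda+p^2)^{-1}(M_+-A_0)\,W\,(M_+-A_0)^*. \tag{18}$$

**Step 2: its effect on $\mathcal A_\infty$.** Let $s$ be a multivalued meromorphic function with
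$$\log|s(z)|=\tfrac12g(z,-p^2)-\tfrac12\log|z+p^2|.$$
It is a unit of $\mathcal N$. It has a simple pole at $-p^2$ and no other zeros or poles. By symmetry, we can choose its constant phase so that $-\kappa s\to1$ as $z\to-\infty$.

We claim that $\tilde\Phi=s\,(M_+-A_0)\Phi$ is a frame of $\tilde Q$. Conditions 1 and 2 follow from (17) and (18). For condition 3, note that
$$\tilde Y=s\begin{pmatrix}-A_0&I\\A_0^2-p^2-z&-A_0\end{pmatrix}Y .$$
The square matrix is invertible for $z\ne-p^2$. At $z=-p^2$ the pole of $s$ cancels, and $\tilde\Phi$ is invertible because $\partial_zM_+(-p^2)>0$. This proves the claim. Also $\tilde\Phi(-\infty)=\Phi(-\infty)$.

Computing the flux of $\log|s|$ shows that $s$ has the jump $e^{i\alpha_j(p)}$ across the $j$th gap, where
$$\alpha_j(p)=\pi\,\omega\big(-p^2,\,E\cap[0,a_j]\big)$$
and $\omega$ is harmonic measure in $\Omega$. So $\mathcal A_\infty(\tilde Q)=e^{i\alpha(p)}\mathcal A_\infty(Q)$.

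The function $\omega(\cdot,E\cap[0,a_j])$ vanishes on $[b_n,\infty)$. Reflection in the coordinate $1/\kappa$ shows that $\alpha$ is an odd analytic function of $1/p$:
$$\alpha(p)=\alpha^{(1)}p^{-1}+\alpha^{(3)}p^{-3}+O(p^{-5}).$$

**Step 3: an Euler scheme.** Put $\mathcal T_pQ=\tau_{-1/p}\tilde Q$ and $\mathrm{KdV}(Q)=3(Q^2)'-Q'''$. By (15),
$$\tilde Q=Q+\frac{Q'}p+\frac{Q''}{2p^2}+\frac{Q'''-(Q^2)'}{4p^3}+O(p^{-4}).$$
Hence, uniformly in $x$ and in $Q\in\mathcal R_m(E)$,
$$\mathcal T_pQ=Q-\frac{\mathrm{KdV}(Q)}{12p^3}+O(p^{-4}),\qquad\mathcal A_\infty(\mathcal T_pQ)=e^{i(\alpha(p)-\eta/p)}\mathcal A_\infty(Q). \tag{19}$$

Fix $y>0$, iterate $\mathcal T_p$ exactly $\lfloor yp\rfloor$ times, and let $p\to\infty$. The potential tends to $Q$, while its image tends to $e^{iy(\alpha^{(1)}-\eta)}\mathcal A_\infty(Q)$. Since $y$ is arbitrary, $\alpha^{(1)}=\eta$.

Put $\zeta=-12\alpha^{(3)}$, and define $q(t)=q(\cdot,t)$ as in the theorem. Fix $h>0$. For $0\le k\le12p^3h$, the images under $\mathcal A_\infty$ of $\mathcal T_p^kq(t)$ and of $q\big(t-k/(12p^3)\big)$ differ by $O(p^{-2})$.

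Sum the first formula of (19) over these $k$, and let $p\to\infty$. The map $U\mapsto\mathrm{KdV}(\mathcal A_\infty^{-1}U)(x)$ is uniformly continuous, so the Riemann sums converge:
$$q(t)-q(t-h)=\int_{t-h}^t\mathrm{KdV}(q(t'))\,dt' .$$
Thus $q$ is a classical solution.

**Step 4: infinitely many gaps.** Let $\zeta^{(N)}$ be the vector just constructed for $E^{(N)}$. Take $m=1$, and let $q_N$ be the solution with $\mathcal A_\infty(q_N(0))=(1,\dots,1)$.

These solutions are bounded by $\ell$. By the equation, for each test function $\varphi$ the maps $t\mapsto\int q_N(x,t)\varphi(x)\,dx$ are Lipschitz uniformly in $N$. So along a subsequence, $q_N(\cdot,t)$ converges weak-$*$ for every $t$.

By Lemmas 4 and 6, $e^{it\zeta_j^{(N)}}$ then converges for every $t$. Hence $\zeta_j^{(N)}$ has a finite limit $\zeta_j$ along this subsequence.

Now take any $m$ and $Q\in\mathcal R_m(E)$, and put $U=\mathcal A_\infty(Q)$. Consider the finite-gap solutions whose initial values have image $(U_j)_{j\le N}$. Along the same subsequence, the proof of (16) shows that for each $t$ they converge locally uniformly in $x$ to $\mathcal A_\infty^{-1}(e^{it\zeta}U)$.

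By bounded convergence, the limit solves the equation in distributions. It is a continuous function of $e^{i(x\eta+t\zeta)}\in U(1)^J$, so it is almost periodic on $\mathbb R^2$. ∎

## 8. Homogeneous sets satisfy (L)

This section does not depend on the previous ones.

**Lemma 12.** *If $E$ is homogeneous and $\ell<\infty$, then $S(\rho)=O(\rho^{-\beta})$ for some $\beta>0$.*

*Proof.* Let $\rho\ge\max(1,\ell)$. The map $u=\rho/(\lambda+\rho)$ sends $-\rho$ to $\infty$, and sends $E\cup\{\infty\}$ to a compact set $\mathsf e\subset[0,1]$. Since $|du/d\lambda|=u^2/\rho$,
$$|[0,y]\setminus\mathsf e|\le y^2\ell/\rho\qquad(0<y\le1).$$

We have $|\mathsf e\cap(u_0-y,u_0+y)|\ge cy$ for $u_0\in\mathsf e$ and $y\le1$, with $c$ independent of $\rho$. For $y\le2u_0$, this follows from bounded distortion on $|u-u_0|<y/4$. For $y>2u_0$, it follows from the last display applied to $[0,y/2]$.

Let $h\,du$ be the equilibrium measure of $\mathsf e$. We claim that
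$$\int h^{1+\epsilon}\,du\le2 \tag{20}$$
for some $\epsilon>0$ independent of $\rho$. Higher integrability of this kind goes back to [JM]. We include a proof because we need the uniformity.

The Stieltjes transform $R$ of $h\,du$ is purely imaginary a.e. on $\mathsf e$, as for every equilibrium measure on the line. So $|R|=\pi h$ there. The function $\operatorname{Re}(-iR)^{-1/2}$ is positive and harmonic in $\mathbb C_+$, and it is comparable to $|R|^{-1/2}$.

Let $\mathsf I$ be an interval of radius $y\le1$ centred at $u_0\in\mathsf e$, and let $h_{\mathsf I}$ be the mean of $h$ over $\mathsf I$. The Poisson representation gives
$$\frac1{|\mathsf I|}\int_{\mathsf I}|R|^{-1/2}\le C|R(u_0+iy)|^{-1/2}\le Ch_{\mathsf I}^{-1/2}.$$
By Chebyshev's inequality and homogeneity, $h>c_1h_{\mathsf I}$ on a subset of $\mathsf I$ of measure at least $c_1|\mathsf I|$, for a uniform constant $c_1>0$.

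For $s\ge1$, almost every point of $\{h>s\}$ is the centre of such an interval with $h_{\mathsf I}=s$. A subcover of bounded overlap gives
$$\int_{\{h>s\}}h\le Cs\,|\{h>c_1s\}|.$$
Multiply by $\epsilon s^{\epsilon-1}$, where $0<\epsilon\le1$, and integrate over $1\le s\le s_0$. This yields
$$\int h\min(h,s_0)^\epsilon\le1+C'\epsilon\int h\min(h,s_0)^\epsilon .$$
Choose $\epsilon$ with $C'\epsilon\le\frac12$ and let $s_0\to\infty$. This proves (20).

Let $\alpha_j$ be the left endpoint of the $j$th gap of $\mathsf e$. Let $w_j$ be the point of that gap where the Green function with pole at $\infty$ is largest. The maximum equals
$$\int\log\Big|\frac{u-w_j}{u-\alpha_j}\Big|\,h(u)\,du .$$
A finite sum of these logarithms is, up to a constant factor, the Hilbert transform of the indicator of $\bigcup(\alpha_j,w_j)$. That set has measure at most $\ell/\rho$. Hölder's inequality, (20) and M. Riesz's theorem give
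$$S(\rho)\le C(\ell/\rho)^{\epsilon/(1+\epsilon)}. \qquad\blacksquare$$
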